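\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[a4paper,scale=0.76]{geometry}

\newtheorem{definition}{Definition}
\newtheorem{lemma}[definition]{Lemma}
\newtheorem{theorem}[definition]{Theorem}
\newtheorem{corollary}[definition]{Corollary}
\newtheorem{assumption}[definition]{Assumption}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\Hc}{\mathcal{H}}
\newcommand{\y}{\langle y\rangle}
\renewcommand{\i}{\mathrm{i}}
\renewcommand{\d}{\,\mathrm{d}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\renewcommand{\phi}{\varphi}
\renewcommand{\epsilon}{\varepsilon}

\begin{document}

\title{Absolutely Continuous Spectrum for Partially Periodic Media\\ with Slowly Decaying Coefficients}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

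\begin{abstract}
We study Schr\"odinger and Helmholtz operators whose coefficients are periodic in some variables and tend to constants in the others. Filonov and Klopp proved in 2004 that the spectrum is purely absolutely continuous when the convergence is faster than every exponential. We prove this for the standard short-range and long-range classes of scattering theory, in every dimension and codimension and at all energies. The proof rests on the regularity of the Bloch transformed field in the quasi-momentum between the Wood anomalies. Slow decay makes the usual analytic continuation unavailable, but guided modes still have holomorphic approximations with error $e^{-cR}$ on discs of radius $c/R$. This is exactly enough to exclude singular spectrum. We also show that guided modes have nonzero group velocity for almost every quasi-momentum.
\end{abstract}

\section{Introduction}

This paper concerns waves in a medium that is periodic in $x\in\R^d$ and becomes homogeneous as $y\in\R^m$ tends to infinity. Examples are a thin crystal, a molecular chain and a periodic optical fibre. We ask whether the spectrum is purely absolutely continuous, so that in particular no wave is trapped by the structure. For fully periodic Schr\"odinger operators the answer is classical: the band functions are analytic in the quasi-momentum $\alpha$, and the argument of Thomas \cite{Thomas} with complex $\alpha$ shows that they are not constant, see \cite{Kuchment}. In the partially periodic case this works at negative energies. At positive energies the guided modes may be embedded in the continuous spectrum of the cell problem, and analytic perturbation theory does not apply to them.

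Scattering by such structures was studied in \cite{DS,Gerard}. Filonov and Klopp \cite{FK} proved absolute continuity by continuing the resolvent of the cell problem through the continuous spectrum. The rate of exponential decay needed for this grows with the energy, so they assumed decay faster than every exponential. Related results cover isotropic Maxwell operators \cite{FK2}, and interactions supported on a hyperplane or a line \cite{FS,EF}. Transport along potentials that are compactly supported in $y$ was studied in \cite{BDMY}, and line defects in planar crystals in \cite{HR}. To our knowledge the decay assumption of \cite{FK} has not been relaxed. It excludes van der Waals and Coulomb tails, and even a periodic array of exponentially decaying atoms.

We replace it by the usual hypotheses of scattering theory. The potential may be the sum of a bounded term of order $|y|^{-1-\epsilon}$ and a term of order $|y|^{-\epsilon}$ whose $y$-gradient has order $|y|^{-1-\epsilon}$. The refractive index may differ from $1$ by a function of the same kind. No smallness and no smoothness in $x$ are required. The main result is Theorem \ref{th:main}.

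Regularity in $\alpha$ also plays a role in the approach of Zhang \cite{Zhang}, which builds on \cite{Kirsch}. There one determines exactly how the Bloch transformed field depends on $\alpha$, finds that it is singular only at the Wood anomalies, and chooses a path in $\alpha$ adapted to this regularity. In \cite{Zhang} the medium is homogeneous above a surface, the field is analytic between the anomalies, and the outcome is a fast quadrature rule. For slowly decaying coefficients we prove a substitute for this analyticity. It implies that, if singular spectrum were present, the cell problem at one fixed energy would have approximate solutions with error $e^{-c/|t|}$ at all complex quasi-momenta $\alpha+te$, where $e$ is a fixed direction and $t$ is small. We then construct a nonzero holomorphic determinant on one side of the real $t$-axis. Such a function cannot be that flat.

Several tools are borrowed. The multipliers of Section 3 are those of Lavine \cite{Lavine} and Froese and Herbst \cite{FH}, and Lemma \ref{lm:sc} follows the scheme of Agmon \cite{Agmon}. Analytic approximation of non-analytic resonance problems appears in \cite{CMR}. The bound for large $\Im t$ is due to Thomas, and the last step is the uniqueness principle behind the Watson--Nevanlinna theorem \cite{Sokal}. We do not treat magnetic fields, anisotropic coefficients, or oscillating tails such as $\sin|y|/|y|$.

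Section 2 sets up the problem. Section 3 contains the estimates for real quasi-momenta. Section 4 studies the dependence of guided modes on the quasi-momentum, and Section 5 treats complex quasi-momenta. The main theorems are proved in Section 6, and Section 7 gives examples.

\section{Bloch transform and the partially periodic problems}

\subsection{The operators}

Let $d,m\geq1$. We write points as $(x,y)\in\R^d\times\R^m$ and put $r=|y|$ and $\y=(1+r^2)^{1/2}$. Let $\Gamma\subset\R^d$ be a lattice, $\Gamma^*=\{n:\,n\cdot\Gamma\subset2\pi\Z\}$ its dual, and $\T=\R^d/\Gamma$. The following assumption is in force throughout.

\begin{assumption}\label{asp}
The functions $V$ and $\rho$ are real, bounded, measurable and $\Gamma$-periodic in $x$, and $\inf\rho>0$. For some $\sigma\in(0,1]$, each of $V$ and $\rho-1$ is a sum $F_l+F_s$ of real periodic functions, where $F_l$ is Lipschitz in $y$ and
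\[
|F_l|+\y|\nabla_yF_l|\leq C\y^{-2\sigma},\qquad |F_s|\leq C\y^{-1-2\sigma}.
\]
\end{assumption}

The operator
\[
H=\rho^{-1}(-\Delta+V)
\]
is self-adjoint in $L^2(\R^{d+m},\rho\d x\d y)$ on the domain $H^2(\R^{d+m})$. It is a Schr\"odinger operator if $\rho=1$. If $V=0$, then $Hu=k^2u$ is the Helmholtz equation with refractive index $\rho$. For comparison we recall the known result.

\begin{theorem}[\cite{FK}, Theorem 1.1]\label{th:FK}
Let $g$ and $V$ be real and $2\pi\Z^d$-periodic in $x$, with $\inf g>0$. If $g-1$, $\Delta g$ and $V$ are $O(e^{-a|y|})$ for every $a>0$, then $-\operatorname{div}g\nabla+V$ has purely absolutely continuous spectrum.
\end{theorem}

\subsection{Bloch transform and Wood anomalies}

Let $\Hc=L^2(\T\times\R^m)$, with norm $\|\cdot\|$ and inner product $(\cdot,\cdot)$ linear in the first argument, and let $\Hc^j=H^j(\T\times\R^m)$. We write $\|w\|_{(R)}$ for the $L^2$-norm over $\{r<R\}$. We regard $w\in\Hc$ as an $L^2(\T)$-valued function of $y$. In integrals over $\R^m$, $|w|$ denotes the norm in $L^2(\T)$. The symbol $\nabla$ means $\nabla_y$, except in Section 7.

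With $D_x=-\i\nabla_x$ and $\alpha\in\C^d$, $\lambda\in\C$, define
\[
P(\alpha,\lambda)=(D_x+\alpha)^2-\Delta_y+V-\lambda\rho:\ \Hc^2\to\Hc .
\]
The Bloch transform turns $H$ into the direct integral, over a cell of $\Gamma^*$, of the self-adjoint operators $H(\alpha)=\rho^{-1}P(\alpha,0)$ in $L^2(\T\times\R^m,\rho)$, see \cite[Section XIII.16]{RS}. The eigenspace of $H(\alpha)$ at $\lambda$ is $\ker P(\alpha,\lambda)$. Its elements are the \emph{guided modes}. We will use the elliptic estimate
\begin{equation}\label{eq:ell}
\|w\|_{\Hc^2}\leq C\big(\|P(\alpha,\lambda)w\|+\|w\|\big)
\end{equation}
and its local and polynomially weighted versions. They are uniform for bounded $(\alpha,\lambda)$.

A real pair $(\alpha,\lambda)$ is a \emph{Wood anomaly} if $|\alpha+n|^2=\lambda$ for some $n\in\Gamma^*$. Otherwise it is \emph{regular}. At a regular pair, the operator $B=(D_x+\alpha)^2-\lambda$ in $L^2(\T)$ satisfies $|B|\geq\beta$ for some $\beta>0$.

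Fix a smooth function $\eta$ on $\R^m$ with $\eta=1$ for $r\leq2$ and $\eta=0$ for $r\geq3$, and put $\eta_R(y)=\eta(y/R)$. Let $\lambda\in\R$ and $\kappa>0$. Multiplying the long-range part of $V-\lambda(\rho-1)$ by $1-\eta_R$ with $R$ large, we obtain a splitting
\begin{equation}\label{eq:split}
\begin{gathered}
P(\alpha,\lambda)=-\Delta_y+B+q+U,\\
|q|+\y|\nabla q|\leq\kappa\y^{-\sigma},\qquad |U|\leq C_\kappa\y^{-1-2\sigma},
\end{gathered}
\end{equation}
with real functions $q$ and $U$.

Finally, fix a nonzero vector $e\in(2\pi)^{-1}\Gamma$, so that $e\cdot n\in\Z$ for all $n\in\Gamma^*$. With $J(\alpha)=2e\cdot(D_x+\alpha)$ we have
\begin{equation}\label{eq:diff}
P(\alpha+te,\lambda')-P(\alpha,\lambda)=tJ(\alpha+te/2)-(\lambda'-\lambda)\rho .
\end{equation}
We call $\alpha\in\R^d$ \emph{generic} if $e\cdot\alpha\notin\Z$ and the numbers $|\alpha+n|$, $n\in\Gamma^*$, are pairwise distinct. Almost every $\alpha$ is generic.

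\section{Estimates for real quasi-momenta}

\subsection{A weighted estimate}

For $0\leq\delta\leq1$ put
\[
\omega=(1+\delta^2r^2)^{-(1+\sigma)/2},\qquad \psi(r)=\int_0^r\omega,\qquad
E(v)=\int_{\R^m}\omega\,\big(|\nabla v|^2+|v|^2\big)\d y .
\]
Since $\psi\leq Cr(1+\delta r)^{-1}$, we have, uniformly in $\delta$,
\begin{equation}\label{eq:psi}
1+\psi\leq C\y^{1+\sigma}\omega .
\end{equation}

\begin{lemma}\label{lm:mult}
Let $|B|\geq\beta$. There are $\delta_0,a,\kappa_0,C>0$, depending only on $\beta,\sigma,m$, with the following property. Let $q$ satisfy \eqref{eq:split} with $\kappa\leq\kappa_0$, and suppose that either
\begin{itemize}
\item[(i)] $0\leq\delta\leq\delta_0$ and $\phi=0$, or
\item[(ii)] $\delta=0$ and $\phi=a\y/(1+\theta\y)$ for some $\theta>0$.
\end{itemize}
For $w\in\Hc^2$ with bounded support, put $v=e^\phi w$ and $f=e^\phi(-\Delta_y+B+q)w$. Then
\begin{equation}\label{eq:mult}
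E(v)\leq C\int_{\R^m}(1+\psi)\,|f|\,\big(|\nabla v|+|v|\big)\d y .
\end{equation}
If $\delta>0$, this holds for all $w\in\Hc^2$.
\end{lemma}

\begin{proof}
Write $X=\int\omega|\nabla v|^2$ and $Y=\int\omega|v|^2$. We have
\[
f=(-\Delta_y+B+q-|\nabla\phi|^2+Z)v,\qquad Z=2\nabla\phi\cdot\nabla+\Delta\phi .
\]
We test this equation with two multipliers.

The first is $Mv$, where $M=2b\cdot\nabla+\operatorname{div}b$ and $b=\psi(r)y/r$. The field $b$ is smooth. Its Jacobian $Db$ is symmetric, with eigenvalues $\omega$ and $\psi/r\geq\omega$. Scaling gives $|\operatorname{div}b|\leq C$ and $|\Delta\operatorname{div}b|+|\Delta\omega|\leq C\delta^2\omega$. Integration by parts yields
\[
\Re(-\Delta_yv,Mv)=2(Db\,\nabla v,\nabla v)-\tfrac12\big((\Delta\operatorname{div}b)v,v\big)\geq2X-C\delta^2Y .
\]
Since $M$ is antisymmetric and commutes with $B$, we have $\Re(Bv,Mv)=0$. By \eqref{eq:psi},
\[
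\Re(qv,Mv)=-((b\cdot\nabla q)v,v)\geq-C\kappa Y .
\]
In case (ii) we have $b=y$ and $\nabla\phi=py$, where $p=a\y^{-1}(1+\theta\y)^{-2}>0$. Hence $Z=pM+y\cdot\nabla p$, and
\[
\Re\big((Z-|\nabla\phi|^2)v,Mv\big)=(pMv,Mv)+\big([y\cdot\nabla|\nabla\phi|^2-(y\cdot\nabla)^2p]v,v\big)\geq-CaY
\]
for $a\leq1$, uniformly in $\theta$. In both cases, therefore,
\begin{equation}\label{eq:m1}
2X\leq\Re(f,Mv)+C(\delta^2+\kappa+a)Y .
\end{equation}

The second multiplier is $\omega\Sigma v$, where $\Sigma=\operatorname{sgn}B$. We have
\[
\Re(-\Delta_yv,\omega\Sigma v)\geq-X-C\delta^2Y,\qquad (Bv,\omega\Sigma v)\geq\beta Y .
\]
Moreover $\Re(Zv,\omega\Sigma v)=0$. Indeed, either $Z=0$, or $\omega=1$ and $Z$ is antisymmetric and commutes with $\Sigma$. Hence
\begin{equation}\label{eq:m2}
\beta Y\leq X+\Re(f,\omega\Sigma v)+C(\delta^2+\kappa+a)Y .
\end{equation}
Adding \eqref{eq:m1} and \eqref{eq:m2} gives \eqref{eq:mult} when $\delta_0,\kappa_0,a$ are small. For $\delta>0$ the function $\psi$ is bounded, and the last claim follows by density.
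\end{proof}

In the rest of this section $(\alpha,\lambda)$ is regular and $P=P(\alpha,\lambda)$. Use \eqref{eq:split} with $\kappa=\kappa_0$, so that $f=e^\phi Pw-Uv$. By \eqref{eq:psi}, $(1+\psi)|U|\leq C\y^{-\sigma}\omega$. Thus the contribution of $U$ to the right side of \eqref{eq:mult} is at most
\[
CE(v)^{1/2}\big(R_0^{-2\sigma}E(v)+\|v\|_{(R_0)}^2\big)^{1/2}
\]
for any $R_0\geq1$. Fixing $R_0$ large, we obtain
\begin{equation}\label{eq:full}
E(e^\phi w)\leq C\int_{\R^m}(1+\psi)\,|e^\phi Pw|\,\big(|\nabla(e^\phi w)|+|e^\phi w|\big)\d y+C\|w\|_{(R_0)}^2 ,
\end{equation}
with $C$ and $R_0$ independent of $\delta$ and $\theta$. For $\delta=0$ and $w$ of bounded support this gives
\begin{equation}\label{eq:car}
\|e^\phi w\|\leq C\big(\|\y e^\phi Pw\|+\|w\|_{(R_0)}\big).
\end{equation}

\subsection{Guided modes and the spectrum of the cell problem}

\begin{lemma}\label{lm:decay}
The space $\ker P$ is finite dimensional, and there is $a>0$ with $e^{a\y}u\in\Hc$ for all $u\in\ker P$. If $\Pi$ is the orthogonal projection in $\Hc$ onto $\ker P$, then
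\begin{equation}\label{eq:obs}
\|w\|_{\Hc^2}\leq C\big(R\|Pw\|+\|1_{\{r>R\}}w\|+\|\Pi w\|\big)
\end{equation}
for all $w\in\Hc^2$ and $R\geq R_0$, with $C$ independent of $R$.
\end{lemma}

\begin{proof}
For $w\in\Hc^2$ and $R\geq1$,
\begin{equation}\label{eq:comm}
\|\y[\Delta_y,\eta_R]w\|\leq C\|w\|_{H^1(2R<r<3R)} .
\end{equation}
Let $u\in\ker P$ and apply \eqref{eq:car} to $\eta_Ru$ in case (ii). Let first $R\to\infty$ and then $\theta\to0$. This gives $\|e^{a\y}u\|\leq C\|u\|_{(R_0)}$. By \eqref{eq:ell} and Rellich's compactness theorem, $\ker P$ is finite dimensional.

Next apply \eqref{eq:car} with $\phi=0$ to $\eta_Rw$. By the local elliptic estimate, the right side of \eqref{eq:comm} is at most $C(\|Pw\|+\|1_{\{r>R\}}w\|)$. Together with \eqref{eq:ell} we get
\begin{equation}\label{eq:obs0}
\|w\|_{\Hc^2}\leq C\big(R\|Pw\|+\|1_{\{r>R\}}w\|+\|w\|_{(R_0)}\big).
\end{equation}
If \eqref{eq:obs} were false, there would be $R_j\geq R_0$ and $\|w_j\|_{\Hc^2}=1$ for which the bracket in \eqref{eq:obs} tends to zero. Every weak limit $w$ satisfies $Pw=0$ and $\Pi w=0$, so $w=0$. Then $\|w_j\|_{(R_0)}\to0$ by compactness, which contradicts \eqref{eq:obs0}.
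\end{proof}

\begin{lemma}\label{lm:sc}
For every $\alpha\in\R^d$, the operator $H(\alpha)$ has no singular continuous spectrum.
\end{lemma}

\begin{proof}
Suppose that $(\alpha,\lambda)$ is regular and $\ker P=0$. For fixed $\alpha$ this excludes only countably many $\lambda$. Let $f\in\Hc$ be supported in $\{r\leq R\}$, where $R\geq R_0$. We claim that $\|(H(\alpha)-\lambda-\i\epsilon)^{-1}f\|_{(R)}$ stays bounded as $\epsilon\to0^+$.

If not, normalization gives $\epsilon_j\to0^+$ and $w_j\in\Hc^2$ with
\[
\|w_j\|_{(R)}=1,\qquad (P-\i\epsilon_j\rho)w_j=f_j,\qquad \|f_j\|\to0,
\]
where $f_j$ is supported in $\{r\leq R\}$. In particular $(f_j,w_j)\to0$. The imaginary part gives $\epsilon_j\|w_j\|^2\to0$, and the real part then gives $\epsilon_j\|w_j\|_{\Hc^1}^2\to0$. By \eqref{eq:full} with $\phi=0$ and $0<\delta\leq\delta_0$,
\[
E(w_j)\leq C_\delta\big(\|f_j\|E(w_j)^{1/2}+\epsilon_j\|w_j\|_{\Hc^1}^2\big)+C .
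\]
So $\limsup E(w_j)\leq C$, with $C$ independent of $\delta$. A subsequence converges in $L^2_{\rm loc}$ to a function $w$ with $Pw=0$, $\|w\|_{(R)}=1$ and $\int\omega|w|^2\leq C$ for every such $\delta$. Letting $\delta\to0$ gives $w\in\Hc$, hence $w\in\Hc^2$. This contradicts $\ker P=0$ and proves the claim.

The singular part of the spectral measure of $f$ is carried by the set of $\lambda$ at which its Poisson integral tends to infinity. We have shown that this set is countable. The functions $f$ of bounded support are dense, so the lemma follows.
\end{proof}

\section{Regularity of guided modes in the quasi-momentum}

\subsection{Branches of guided modes}

Embedded eigenvalues need not persist when $\alpha$ varies. We therefore work on measurable sets of quasi-momenta instead of intervals. Once a point $\alpha_*\in\R^d$ is fixed, we abbreviate $P(t,\lambda)=P(\alpha_*+te,\lambda)$ and $J(t)=J(\alpha_*+te)$.

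\begin{definition}
A \emph{branch} consists of a point $\alpha_*$, a compact set $K\subset\R$ of positive measure and a continuous function $\lambda:K\to\R$ with the following properties.
\begin{enumerate}
\item For $t\in K$, the point $\alpha_*+te$ is generic and the pair $(\alpha_*+te,\lambda(t))$ is regular.
\item The orthogonal projection $\Pi(t)$ onto $\ker P(t,\lambda(t))$ is nonzero and norm continuous on $K$.
\item There are $a,C>0$ with $\|e^{a\y}\Pi(t)\|\leq C$ for all $t\in K$.
\end{enumerate}
\end{definition}

For real $(\alpha,\lambda)$, the projection onto $\ker P(\alpha,\lambda)$ is the strong limit of $(1+jP(\alpha,\lambda)^2)^{-1}$ as $j\to\infty$. Its matrix elements are thus Borel functions of $(\alpha,\lambda)$, and the pairs with $\ker P(\alpha,\lambda)\neq0$ form a Borel set.

\begin{lemma}\label{lm:select}
Let $\mathcal Z$ be a Borel set of regular pairs with $\ker P(\alpha,\lambda)\neq0$. Its projection to the $\alpha$-space is a Borel set. If this set has positive measure, there is a branch with $(\alpha_*+te,\lambda(t))\in\mathcal Z$ for all $t\in K$.
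\end{lemma}

\begin{proof}
Each $H(\alpha)$ has at most countably many eigenvalues. By the Lusin--Novikov theorem \cite[Theorem 18.10]{Kechris}, the projection is Borel and $\mathcal Z$ contains the graph of a Borel function $\lambda(\alpha)$ defined on it. Discard the non-generic $\alpha$. By Fubini's theorem, some line $\alpha_*+\R e$ meets the remaining set in positive measure.

By Lemma \ref{lm:decay}, $t\mapsto\Pi(t)$ is a Borel map into the separable space of Hilbert--Schmidt operators, and for each $t$ there is an integer $j$ with $\|e^{\y/j}\Pi(t)\|\leq j$. One value of $j$ works on a set of positive measure. Lusin's theorem, applied to $\lambda$ and $\Pi$ on this set, gives $K$.
\end{proof}

Let $t,t'\in K$, $u\in\operatorname{ran}\Pi(t)$ and $u'\in\operatorname{ran}\Pi(t')$. From \eqref{eq:diff} and self-adjointness,
\begin{equation}\label{eq:HF0}
\big(\lambda(t)-\lambda(t')\big)(\rho u,u')=(t-t')\big(J(\tfrac{t+t'}2)u,u'\big).
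\end{equation}
Take $u'=\Pi(t')u$ and let $t'\to t$ in $K$. At every non-isolated point of $K$, the derivative $\lambda'(t)$ along $K$ then exists, and
\begin{equation}\label{eq:HF}
(J(t)u,u)=\lambda'(t)(\rho u,u)\qquad\text{for all }u\in\operatorname{ran}\Pi(t).
\end{equation}
We call a branch \emph{stationary} if $\lambda'=0$ almost everywhere on $K$.

\begin{lemma}\label{lm:null}
If $\lambda(K)$ has measure zero, the branch is stationary.
\end{lemma}

\begin{proof}
The set where $\lambda'\neq0$ is a countable union of sets on each of which $|\lambda(t)-\lambda(t')|\geq c|t-t'|$ for some $c>0$. Each of them is a Lipschitz image of a subset of $\lambda(K)$, and so has measure zero.
\end{proof}

\subsection{Holomorphic approximation}

We need a classical estimate of two-constants type.

\begin{lemma}\label{lm:two}
Let $F$ be holomorphic in $|t|<6h$ with values in a Banach space, and $\|F\|\leq1$. If $\|F\|\leq\epsilon$ on a subset of $[-h,h]$ of measure greater than $h$, then $\|F(t)\|\leq C\epsilon^{1/5}$ for all complex $|t|\leq h$. The constant $C$ is absolute.
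\end{lemma}

\begin{proof}
We may take $h=1$ and $\epsilon$ small. For $N\geq1$, the set contains points $t_0,\dots,t_N$ with $|t_i-t_j|\geq|i-j|/N$. On $|t|\leq1$, the Lagrange interpolant of $F$ at these points is bounded by
\[
\epsilon\sum_{j=0}^N\frac{2^NN^N}{j!\,(N-j)!}=\epsilon\,\frac{(4N)^N}{N!}\leq11^N\epsilon .
\]
Hermite's remainder formula bounds the interpolation error by $\frac65(\frac25)^{N+1}\leq2^{-N}$. Now choose $N=\lfloor\log(1/\epsilon)/\log22\rfloor$.
\end{proof}

The next theorem takes the place of analyticity between the Wood anomalies. It converts information on a measurable set of real quasi-momenta into information on a full complex neighbourhood.

\begin{theorem}\label{th:flat}
Suppose that a stationary branch exists. Then there are a regular pair $(\alpha_*,\lambda_0)$ with $\alpha_*$ generic, and $c,C>0$, with the following property. For every sufficiently small $t\in\C\setminus\{0\}$ there is a nonzero $w\in\Hc^2$ of bounded support with
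\begin{equation}\label{eq:flat}
\|\y P(t,\lambda_0)w\|\leq Ce^{-c/|t|}\,\|\y^{-1}w\| .
\end{equation}
\end{theorem}

\begin{proof}
Let $K_0\subset K$ be the set where $\lambda'=0$. After moving $\alpha_*$ along the line, we may assume that $0\in K_0$ and that $0$ is a density point of $K_0$. Put $\lambda_0=\lambda(0)$ and choose a unit vector $u_0\in\operatorname{ran}\Pi(0)$.

For small $t\in K$ we have $|\lambda(t)-\lambda_0|\leq|t|$. Since $\Pi(t)\to\Pi(0)$ in norm, there is a unique $u(t)\in\operatorname{ran}\Pi(t)$ with $\Pi(0)u(t)=u_0$, and $u(t)\to u_0$ as $t\to0$. Moreover $\|1_{\{r>R\}}u(t)\|\leq Ce^{-aR}$.

Below, $R$ is large and $h=c_0/R$, where $c_0$ is a small constant chosen in Steps 1 and 2. All constants are independent of $R$, and $c>0$ may decrease from line to line.

\smallskip
\emph{Step 1: a holomorphic left inverse.} Define $T(t,z):\Hc^2\to\Hc\times\Hc\times\operatorname{ran}\Pi(0)$ by
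\[
T(t,z)w=\big(RP(t,z)w,\ 1_{\{r>R\}}w,\ \Pi(0)w\big).
\]
By \eqref{eq:obs}, $T(0,\lambda_0)$ has a left inverse $L$ with $\|L\|\leq C$. By \eqref{eq:diff}, $\|T(t,z)-T(0,\lambda_0)\|\leq Cc_0$ on the polydisc
\[
\mathbb D=\{|t|<24h,\ |z-\lambda_0|<24h\}.
\]
For small $c_0$, the operator $L(t,z)=(LT(t,z))^{-1}L$ is therefore a left inverse of $T(t,z)$, holomorphic on $\mathbb D$, with $\|L(t,z)\|\leq2\|L\|$. Put $v(t,z)=L(t,z)(0,0,u_0)$. Applying $L(t,z)T(t,z)=I$ to $u_0$ and to $u(t)$, we find
\begin{align}
\|v(t,z)-u_0\|_{\Hc^2}&\leq C(c_0+e^{-aR})&&\text{on }\mathbb D,\label{eq:v0}\\
\|v(t,\lambda(t))-u(t)\|_{\Hc^2}&\leq Ce^{-aR}&&\text{for }t\in K,\ |t|\leq2h.\label{eq:v1}
\end{align}
The constant in \eqref{eq:v0} does not depend on $c_0$.

\smallskip
\emph{Step 2: a holomorphic approximate eigenvalue.} Define
\[
\Phi(t,z)=\frac{(J(t/2)v(t,z),u_0)}{(\rho v(t,z),u_0)} .
\]
By \eqref{eq:HF}, $(J(0)u_0,u_0)=0$. In view of \eqref{eq:v0}, we can fix $c_0$ so that for large $R$ we have $\|v(t,z)-u_0\|\leq1/4$ on $\mathbb D$, the denominator is bounded away from zero, and $|\Phi|\leq1/8$.

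Let $|t|<12h$. By Cauchy's estimate, $z\mapsto\lambda_0+t\Phi(t,z)$ is a contraction of the disc $|z-\lambda_0|\leq12h$, with constant $1/8$. Its fixed point $z(t)$ is holomorphic in $t$, and $|z(t)-\lambda_0|\leq|t|/8$. Put $v(t)=v(t,z(t))$.

For $t\in K$ with $|t|\leq2h$, equations \eqref{eq:HF0} and \eqref{eq:v1} show that
\[
\lambda(t)=\lambda_0+t\Phi(t,\lambda(t))+O(e^{-aR}).
\]
The contraction property gives $z(t)-\lambda(t)=O(e^{-aR})$. Cauchy's estimate gives $\|\partial_zv\|_{\Hc^2}\leq CR$ for $|z-\lambda_0|\leq12h$. Hence
\begin{equation}\label{eq:onK}
|z(t)-\lambda(t)|+\|v(t)-u(t)\|_{\Hc^2}\leq Ce^{-cR}\qquad\text{for }t\in K,\ |t|\leq2h .
\end{equation}

\smallskip
\emph{Step 3: the residual is small on a complex disc.} The function
\[
t\mapsto\big(P(t,z(t))v(t),\ 1_{\{r>R\}}v(t)\big)
\]
is holomorphic and bounded by $C$ in $|t|<12h$. By \eqref{eq:onK}, it is $O(e^{-cR})$ on $K\cap[-2h,2h]$. Since $0$ is a density point, Lemma \ref{lm:two} applies with $2h$ in place of $h$. It gives
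\begin{equation}\label{eq:res}
\|P(t,z(t))v(t)\|+\|1_{\{r>R\}}v(t)\|\leq Ce^{-cR}\qquad\text{for all complex }|t|\leq2h .
\end{equation}

\smallskip
\emph{Step 4: the approximate eigenvalue is almost constant.} By \eqref{eq:res} and Cauchy's estimate,
\[
J(t)v(t)-z'(t)\rho v(t)+P(t,z(t))v'(t)=O(e^{-cR})\qquad\text{in $\Hc$, for }|t|\leq h .
\]
Take $t\in K_0\cap[-h,h]$ and pair this with $u(t)$. The first term is $O(e^{-cR})$ by \eqref{eq:onK}, because $(J(t)u(t),u(t))=0$. The third term equals $(\lambda(t)-z(t))(\rho v'(t),u(t))$. It is also $O(e^{-cR})$, because $\|v'(t)\|\leq CR$. As $(\rho v(t),u(t))$ is bounded away from zero, we conclude that $z'(t)=O(e^{-cR})$ on $K_0\cap[-h,h]$.

In $|t|<6h$ we have $|z'|\leq1$ by Cauchy's estimate. A second use of Lemma \ref{lm:two} shows that $z'(t)=O(e^{-cR})$ for all complex $|t|\leq h$. Since $z(0)=\lambda_0$, it follows from \eqref{eq:res} that
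\begin{equation}\label{eq:res2}
\|P(t,\lambda_0)v(t)\|+\|1_{\{r>R\}}v(t)\|\leq Ce^{-cR}\qquad\text{for }|t|\leq h .
\end{equation}

\smallskip
\emph{Step 5: truncation.} Given a small $t\neq0$, take $R=c_0/|t|$ and $w=\eta_Rv(t)$. By \eqref{eq:res2}, \eqref{eq:comm} and the local elliptic estimate, $\|\y P(t,\lambda_0)w\|\leq Ce^{-cR}$. Fix $R_*$ with $\|u_0\|_{(R_*)}\geq1/2$. For $R\geq R_*$ we have $\|w\|_{(R_*)}\geq1/4$, so $\|\y^{-1}w\|$ is bounded below. This proves \eqref{eq:flat}.
\end{proof}

\section{Complex quasi-momenta}

In this section $(\alpha_*,\lambda_0)$ is regular and $\alpha_*$ is generic. Put $s=(1+\sigma)/2\leq1$ and $t=\xi+\i\tau$ with $\tau>0$. With $q$ and $U$ from \eqref{eq:split} at $\lambda=\lambda_0$, write
\begin{gather*}
P(t,\lambda_0)=P_q(t)+U,\qquad P_q(t)=-\Delta_y+B(t)+q,\\
B(t)=(D_x+\alpha_*+te)^2-\lambda_0=B(\xi)+\i\tau J(\xi)-\tau^2|e|^2 .
\end{gather*}
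Let $\gamma=\operatorname{dist}(e\cdot\alpha_*,\Z)>0$. For small $|\xi|$, each eigenvalue $2e\cdot(\alpha_*+\xi e+n)$ of $J(\xi)$ has modulus at least $\gamma$ and has the sign of $e\cdot(\alpha_*+n)$. Expanding in Fourier modes gives Thomas' bound
\begin{equation}\label{eq:thomas}
\|(-\Delta_y+B(t))^{-1}\|\leq(\gamma\tau)^{-1}.
\end{equation}

We need a weighted bound that is uniform as $\tau\to0^+$. The term $\i\tau J$ damps some propagating modes and amplifies others, and $q$ couples them. The proof separates the two kinds by projections that depend on $y$.

\begin{lemma}\label{lm:lap}
There are $\xi_0,\tau_0,\kappa_1,C>0$ such that, for $|\xi|\leq\xi_0$, $0<\tau\leq\tau_0$ and $\kappa\leq\kappa_1$,
\[
\|\y^{-s}w\|\leq C\|\y^sP_q(t)w\|\qquad\text{for all }w\in\Hc^2 .
\]
\end{lemma}

\begin{proof}
Put $f=P_q(t)w$, and assume that $A=\|\y^sf\|$ is finite. For small $\xi_0$ we have $|B(\xi)|\geq\beta>0$ uniformly in $|\xi|\leq\xi_0$. Use Lemma \ref{lm:mult} for $B(\xi)$ with $\delta=\delta_0$. Then $\psi$ is bounded and $\omega$ is comparable to $\y^{-2s}$. With $E=E(w)$ we obtain
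\begin{equation}\label{eq:l1}
E\leq CAE^{1/2}+C\tau\|w\|_{\Hc^1}^2 .
\end{equation}
It remains to control the last term.

Let $\mathcal O=\{n\in\Gamma^*:|\alpha_*+n|^2<\lambda_0\}$, a finite set, and let $Q$ be the projection onto these Fourier modes. The real part of $(f,(1-Q)w)$ gives, for small $\tau_0$,
\[
\|(1-Q)w\|\leq C(\|f\|+\kappa\|w\|).
\]
The real part of $(f,w)$ gives $\|w\|_{\Hc^1}\leq C(\|w\|+\|f\|)$. Thus, for small $\kappa$,
\begin{equation}\label{eq:l2}
\|w\|_{\Hc^1}\leq C(\|Qw\|+A).
\end{equation}

Since $\alpha_*$ is generic, the eigenvalues $|\alpha_*+n|^2-\lambda_0$ of $B(0)$ are simple. For each $n\in\mathcal O$, fix a small circle around this eigenvalue. Let $Q_n(y)$ be the corresponding Riesz projection of the self-adjoint operator $B(\xi)+q(\cdot,y)$ in $L^2(\T)$. It is well defined for small $\xi_0$ and $\kappa$. Put
\[
S(y)=\sum_{n\in\mathcal O}\operatorname{sgn}\big(e\cdot(\alpha_*+n)\big)\,Q_n(y),
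\]
and let $S_0$ be the same operator for $q=0$. Then $S(y)$ is self-adjoint and commutes with $B(\xi)+q(\cdot,y)$. By the resolvent identity, $\|S(y)-S_0\|\leq C\kappa$, and $S$ is Lipschitz in $y$ with local constant at most $C\kappa\y^{-1-\sigma}$.

The numbers $((B(\xi)+q)w,Sw)$, $(w,Sw)$ and $(\nabla w,S\nabla w)$ are real. Hence
\[
\Im(f,Sw)=\Im\big(\nabla w,\nabla(Sw)-S\nabla w\big)+\tau\Re(J(\xi)w,Sw).
\]
The left side is $O(AE^{1/2})$, and the first term on the right is $O(\kappa E)$. Also $(J(\xi)w,S_0w)\geq\gamma\|Qw\|^2$. It follows that
\[
\gamma\tau\|Qw\|^2\leq C\big(AE^{1/2}+\kappa E+\kappa\tau\|w\|_{\Hc^1}^2\big).
\]
For small $\kappa$, this and \eqref{eq:l2} give $\tau\|w\|_{\Hc^1}^2\leq C(AE^{1/2}+\kappa E+A^2)$. Inserting this into \eqref{eq:l1} and decreasing $\kappa_1$ once more, we get $E\leq CA^2$.
\end{proof}

\begin{theorem}\label{th:nostat}
There is no stationary branch.
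\end{theorem}

\begin{proof}
Suppose there is one, and take $(\alpha_*,\lambda_0)$ from Theorem \ref{th:flat}. Fix the splitting \eqref{eq:split} with $\kappa\leq\min(\kappa_1,\gamma\tau_0/2)$. Choose $\tau_1>\tau_0$ with $\gamma\tau_1>2\|q+U\|_\infty$, and let
\[
\mathcal R=\{\xi+\i\tau:\ |\xi|<\xi_0,\ 0<\tau<\tau_1\}.
\]

Multiplication by $q$ is compact from $\Hc^2$ to $\Hc$. By \eqref{eq:thomas}, $P_q(t)$ is therefore Fredholm of index zero for $t\in\mathcal R$. For $\tau\leq\tau_0$ it is injective by Lemma \ref{lm:lap}. For $\tau\geq\tau_0$ it has an inverse of norm at most $2/(\gamma\tau_0)$ in $\Hc$, by \eqref{eq:thomas}. Introduce the weighted spaces
\[
\mathcal X=\{w:\y^{-s}w\in\Hc^2\},\qquad \mathcal Y=\{f:\y^sf\in\Hc\}.
\]
By these bounds and the weighted form of \eqref{eq:ell}, $G(t)=P_q(t)^{-1}:\mathcal Y\to\mathcal X$ is holomorphic in $\mathcal R$, with norm bounded by a constant $C_G$.

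Since $\y^{2s}|U|\leq C\y^{-\sigma}$, the operator $U:\mathcal X\to\mathcal Y$ is compact. Choose an operator of finite rank, $Fw=\sum_{j=1}^N\ell_j(w)f_j$, with $\|U-F\|\leq1/(2C_G)$. Define
\[
\widetilde G(t)=\big(I+G(t)(U-F)\big)^{-1}G(t),\qquad
\Theta(t)=\det\big(\delta_{ij}+\ell_i(\widetilde G(t)f_j)\big)_{i,j=1}^N .
\]
Both are bounded and holomorphic in $\mathcal R$. On $\mathcal X$ we have
\begin{equation}\label{eq:fact}
I+G(t)U=\big(I+G(t)(U-F)\big)\big(I+\widetilde G(t)F\big).
\end{equation}

\emph{The function $\Theta$ is not identically zero.} If $\Theta(t)=0$, then by \eqref{eq:fact} there is a nonzero $w\in\mathcal X$ with $w=-G(t)Uw$. As $Uw\in\Hc$, we get $w\in\Hc^2$ and $P(t,\lambda_0)w=0$. By \eqref{eq:thomas}, $\gamma\tau\leq\|q+U\|_\infty$. So $\Theta(t)\neq0$ when $\tau>\tau_1/2$.

\emph{The function $\Theta$ is very small near $0$.} By Cramer's rule, $\|(I+\widetilde G(t)F)^{-1}\|\leq C/|\Theta(t)|$ whenever $\Theta(t)\neq0$. For $w\in\Hc^2$ of bounded support, \eqref{eq:fact} gives $(I+\widetilde G(t)F)w=\widetilde G(t)P(t,\lambda_0)w$. Hence
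\[
|\Theta(t)|\,\|\y^{-s}w\|\leq C\|\y^sP(t,\lambda_0)w\| .
\]
Since $s\leq1$, Theorem \ref{th:flat} yields $|\Theta(t)|\leq Ce^{-c/|t|}$ for all small $t\in\mathcal R$.

For a large number $\mu$, the function $\zeta\mapsto\Theta(-1/\zeta)$ is thus holomorphic in the half-plane $\Im\zeta\geq\mu$ and bounded there by $Ce^{-c|\zeta|}$. Consequently
\[
\int_\R\frac{\log|\Theta(-1/(\nu+\i\mu))|}{1+\nu^2}\d\nu=-\infty .
\]
A bounded holomorphic function in a half-plane with divergent logarithmic integral vanishes identically \cite[Chapter III]{Koosis}. So $\Theta$ vanishes on a disc, and hence on all of $\mathcal R$. This is a contradiction.
\end{proof}

\section{Absolute continuity of the spectrum}

\begin{theorem}\label{th:main}
Let $d,m\geq1$ and let Assumption \ref{asp} hold. Then the spectrum of $H=\rho^{-1}(-\Delta+V)$ is purely absolutely continuous.
\end{theorem}

\begin{proof}
Let $\Lambda\subset\R$ be a Borel set of measure zero. For each $n$, the set $\{\alpha:|\alpha+n|^2\in\Lambda\}$ has measure zero. So for almost every $\alpha$, all pairs $(\alpha,\lambda)$ with $\lambda\in\Lambda$ are regular.

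Let $\mathcal Z$ be the set of regular pairs with $\lambda\in\Lambda$ and $\ker P(\alpha,\lambda)\neq0$. If its projection to the $\alpha$-space had positive measure, Lemma \ref{lm:select} would give a branch with $\lambda(K)\subset\Lambda$. This branch would be stationary by Lemma \ref{lm:null}, contrary to Theorem \ref{th:nostat}.

Hence, for almost every $\alpha$, the operator $H(\alpha)$ has no eigenvalue in $\Lambda$. By Lemma \ref{lm:sc}, the spectral projection $1_\Lambda(H(\alpha))$ vanishes for these $\alpha$. Since $1_\Lambda(H)$ is the direct integral of these projections, $1_\Lambda(H)=0$.
\end{proof}

The same argument shows that guided modes transport energy along the structure, whether or not they are embedded.

\begin{theorem}
Let Assumption \ref{asp} hold. For almost every $\alpha\in\R^d$, every eigenfunction $u$ of $H(\alpha)$ whose eigenvalue is not at a Wood anomaly satisfies $(e\cdot(D_x+\alpha)u,u)\neq0$.
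\end{theorem}

\begin{proof}
Let $\mathcal Z$ be the set of regular pairs at which $\ker P\neq0$ and the form $(Ju,u)$ is not definite on $\ker P$. Definiteness means that $\Pi J\Pi\geq\Pi/j$ or $-\Pi J\Pi\geq\Pi/j$ for some integer $j\geq1$. Since $J\Pi=J(1+P^2)^{-1}\Pi$ has Borel matrix elements, $\mathcal Z$ is a Borel set. By \eqref{eq:HF}, any branch in $\mathcal Z$ is stationary. Now apply Lemma \ref{lm:select} and Theorem \ref{th:nostat}.
\end{proof}

\section{Examples}

We first show that Theorem \ref{th:main} contains Theorem \ref{th:FK}. In this section $\nabla$ is the full gradient.

\begin{corollary}
Let $V$ be as in Assumption \ref{asp}. Let $g$ be real, Lipschitz and $\Gamma$-periodic in $x$, with $\inf g>0$ and
\[
|g-1|\leq C\y^{-2\sigma},\qquad |\nabla g|+|\Delta g|\leq C\y^{-1-2\sigma}.
\]
Then $-\operatorname{div}g\nabla+V$ has purely absolutely continuous spectrum in $L^2(\R^{d+m})$.
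\end{corollary}

\begin{proof}
As in \cite{FK}, we use the Liouville transform $u\mapsto g^{1/2}u$. It is unitary from $L^2(\R^{d+m})$ onto $L^2(\R^{d+m},g^{-1})$, and it carries the operator to $\rho^{-1}(-\Delta+\widetilde V)$ with
\[
\rho=\frac1g,\qquad \widetilde V=\frac Vg+\frac{\Delta g}{2g}-\frac{|\nabla g|^2}{4g^2}.
\]
These coefficients satisfy Assumption \ref{asp}.
\end{proof}

Under the hypotheses of Theorem \ref{th:FK}, interior elliptic estimates show that $\nabla g$ also decays faster than every exponential, so the corollary applies. The following cases lie outside Theorem \ref{th:FK}. In each of them the spectrum is purely absolutely continuous by Theorem \ref{th:main}.

\medskip\noindent
{\bf Example 1.} Let $\rho=1$ and $V(x,y)=\sum_{\ell\in\Gamma}v(x-\ell,y)$, where $v$ is real and
\[
|v(X)|\leq C(1+|X|)^{-d-1-\epsilon},\qquad X\in\R^{d+m}.
\]
Then $V=O(\y^{-1-\epsilon})$. This covers chains and sheets in $\R^3$ of bounded atomic potentials with Yukawa tails, or with van der Waals tails of order $|X|^{-6}$.

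\medskip\noindent
{\bf Example 2.} Let $\rho=1$ and $V(x,y)=Z(x)\y^{-\epsilon}$, where $Z$ is any real, bounded, periodic function and $\epsilon>0$ is arbitrary. The case $\epsilon=1$ is a periodically modulated Coulomb tail.

\medskip\noindent
{\bf Example 3.} Let $V=0$, and let $\rho$ be any bounded, measurable, periodic refractive index with $\inf\rho>0$ and $\rho-1=O(\y^{-1-\epsilon})$. This describes a graded-index grating or fibre, possibly with a discontinuous core.

\end{document}
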